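\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\diam}{\mathrm{diam}\,}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calZ}{\mathcal{Z}}

\title{The zero mass limit in the $N$ body problem and the time of validity of the restricted approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider $N$ gravitating bodies with arbitrary masses and one more body of mass $m\to0$.
On an energy level the limit is not the restricted problem: the light body can move fast along
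a collision chain joining the heavy bodies and push them apart.
We find all collision free limits. They are described by an explicit control system.
We then add the light body, with bounded initial velocity, to a quasiperiodic motion of $N\ge3$ bodies,
for example to a KAM motion of the planetary problem.
The shortest time in which it can disperse the system beyond any given radius is asymptotic to
$\ln(1/m)/(2\gamma)$, where $\gamma$ is an explicit average over the unperturbed motion.
At earlier times its influence tends to zero.
\end{abstract}

\section{Introduction}

\subsection{Systems with a light body}

Consider $N\ge2$ point masses $M_1,\dots,M_N$ with positions $q=(q_1,\dots,q_N)$, $q_i\in\R^d$, $d=2,3$.
A pair $e=\{i,j\}$ will be called an edge. Set
$$
r_e=r_{ij}=|q_j-q_i|,\qquad n_{ij}=\frac{q_j-q_i}{r_{ij}},\qquad \diam q=\max_e r_e .
$$
Gradients and scalar products in the configuration space are taken in the mass metric
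$\|\dot q\|^2=\sum M_i|\dot q_i|^2$. The equations of motion and the energy are
\begin{equation}
\label{eq:N}
\ddot q=\nabla U,\qquad H(z)=\frac12\|\dot q\|^2-U(q),\qquad U=\sum_{i<j}\frac{M_iM_j}{r_{ij}},
\end{equation}
where $z=(q,\dot q)$. Let $\varphi^t$ be the phase flow.

Add a body of small mass $m$ with position $x$. Then
\begin{equation}
\label{eq:full}
\ddot q_i=\nabla_iU+m\frac{x-q_i}{|x-q_i|^3},\qquad
\ddot x=-\sum_iM_i\frac{x-q_i}{|x-q_i|^3},
\end{equation}
and the total energy is
$$
\calE=H(z)+\frac m2|\dot x|^2-\sum_i\frac{mM_i}{|x-q_i|}.
$$
Double collisions of the light body are regularized in the usual way.
The solutions whose existence we prove have no collisions.

For $m=0$ we get the restricted problem, in which the heavy bodies obey (\ref{eq:N}).
It approximates (\ref{eq:full}) on a fixed time interval if the velocity of the light body is bounded.
But an energy level contains velocities of order $m^{-1/2}$, and close encounters can accelerate the light body.
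So there are two questions.
\begin{itemize}
\item What are the limits, as $m\to0$, of solutions with bounded energy?
\item If the initial velocity of the light body is bounded, for how long can its mass be neglected?
\end{itemize}
We answer the first question for all collision free limits, and the second one for quasiperiodic motions.
The masses $M_i$ are fixed and arbitrary throughout.

\subsection{The limit control system}

A body with large speed $V$ is noticeably deflected only at distances of order $V^{-2}$ from the heavy bodies.
Thus it moves as in a degenerate billiard, in the sense of Bolotin \cite{Bol}, with the scatterer $\{q_1,\dots,q_N\}$.
Its trajectories are close to polygons, called collision chains.
A flight along an edge $e$ takes time $r_e/V$ and gives outward impulses $mV$ to both ends of the edge.
This amounts to a repelling force $2K/r_e$, where $K=mV^2/2$.
If the fraction of time spent on the edge $e$ is $\theta_e$, we expect that
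\begin{equation}
\label{eq:control}
\ddot q=\nabla U+2K\sum_e\theta_e\nabla\ln r_e,\qquad
\dot K=-2K\sum_e\theta_e\frac{\dot r_e}{r_e}.
\end{equation}
A control is a measurable function $\theta(t)=(\theta_e(t))$ with $\theta_e\ge0$ and $\sum\theta_e=1$.
For any control, system (\ref{eq:control}) preserves the momentum, the angular momentum and the sum $E=H+K$.

Shadowing of collision chains goes back to the second species solutions of Poincar\'e \cite{Poi}.
It was developed by Bolotin, MacKay and Negrini \cite{BM,BN,Bol}, and by Knauf \cite{Kna} for fixed centers and high energy.
In these works the limit billiard is given in advance.
Here the number of encounters per unit time tends to infinity, the scatterers recoil,
and their limit motion has to be found. The shadowing theorems of \cite{Bol} do not cover this case.

Two other ideas come from earlier work.
A light body which circulates among heavy ones and pushes them apart appears in Gerver's heuristic model \cite{Ger}
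of a noncollision singularity.
Switching between fast hyperbolic motions was used to gain energy by Bolotin and Treschev \cite{BT} and by Gelfreich and Turaev \cite{GT}.
Br\"annstr\"om, De Simone and Gelfreich \cite{BG,BDG} used it to steer slow variables of smooth slow-fast Hamiltonian systems.
Besides realizing this mechanism in (\ref{eq:full}), we prove that there is no other one.
This is what gives a classification of the limits and the exact constant in the instability time.

\subsection{Examples}

1. Two heavy bodies. There is only one edge, and $K=c/r^2$ with a constant $c$.
The limit system is the Kepler problem with an additional repelling potential $c/r^2$.

2. Bodies at rest. Take any configuration $q$ without collisions, and set
$$
K=\frac{U(q)}2,\qquad \theta_{ij}=\frac{M_iM_j}{r_{ij}U(q)} .
$$
Then $q$ is an equilibrium of (\ref{eq:control}).
By Theorem \ref{thm:limit} below, one light body can keep $N$ heavy bodies almost motionless,
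in any configuration and for any given time.

3. The planetary problem. If the planets are small enough, a set of positive measure near circular coplanar motions
is filled with quasiperiodic solutions \cite{Arn,Fej,CP}.
Clarke, F\'ejoz and Guardia \cite{CFG1,CFG2} proved Arnold diffusion, including a large drift of a semimajor axis,
in special regimes with widely separated planets. Their instability times are negative powers of the small parameters.
Theorem \ref{thm:time} below is of a different kind, since the added body crosses the orbits of the planets.
It applies to almost every one of the quasiperiodic solutions, and the time is logarithmic in $m$.
For two small planets on almost circular coplanar orbits with radii $a_1<a_2$ and synodic period $T_s$,
the constant $\gamma$ is close to
$$
\frac1{T_s}\ln\frac{a_2+a_1}{a_2-a_1}.
$$

\section{Main results}

\subsection{The zero mass limit}

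We write $K_+=\max(K,0)$, and $1_\Delta$ for the indicator function of a set $\Delta$.

\begin{thm}
\label{thm:limit}
Let $q(t)$, $0\le t\le T$, be a continuous curve without collisions, and let $E\in\R$. The following are equivalent.
\begin{itemize}
\item[(a)] There are a sequence $m\to0$ and solutions of (\ref{eq:full}) on $[0,T]$ such that $\calE\to E$
and the positions of the heavy bodies converge uniformly to $q(t)$.
\item[(b)] Such solutions, free of collisions, exist for all small $m>0$.
\item[(c)] The velocity $\dot q$ exists and is Lipschitz, and there are a control $\theta$ and an interval $\Delta\subset[0,T]$,
possibly empty, such that almost everywhere
\begin{equation}
\label{eq:limit}
\ddot q=\nabla U+2\big(E-H(q,\dot q)\big)_+\,1_\Delta\sum_e\theta_e\nabla\ln r_e .
\end{equation}
\end{itemize}
The equivalence remains true if in (a) and (b) we require $x(t)$ to be uniformly bounded, and in (c) we require $\Delta=[0,T]$.
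\end{thm}

Nothing is assumed about the light body in (a).
When $H<E$, the interval $\Delta$ is the time which it spends among the heavy bodies.

\subsection{Instability of quasiperiodic motions}

Let $N\ge3$, and let $z^0(t)=(q^0(t),\dot q^0(t))$ be a quasiperiodic solution of (\ref{eq:N}).
Its closure is an invariant torus $\Gamma$ without collisions. We impose the following conditions.
\begin{itemize}
\item[(A)] The linearized flow grows subexponentially: $t^{-1}\ln\max_\Gamma\|D\varphi^t\|\to0$ as $t\to+\infty$.
\item[(B)] The solution is not homographic, that is, some ratio $r_e/r_{e'}$ is not constant.
\item[(C)] At $t=0$ no three bodies are collinear. If $d=3$, then in addition the angular momentum $G$
about the center of mass is nonzero, and either $N\ge4$ and the bodies are not coplanar,
or $N=3$ and their plane is not orthogonal to $G$.
\end{itemize}
Condition (A) holds if the torus is Lagrangian, possibly after reduction of symmetry.
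Indeed, the linearized flow is then block triangular with bounded diagonal blocks, and so it grows polynomially.
Thus (A) holds for maximal KAM tori. Conditions (B) and (C) exclude only a set of initial data of measure zero.

Define
\begin{equation}
\label{eq:gamma}
g(z)=\max_e\Big(-\frac{\dot r_e}{r_e}\Big),\qquad
\gamma=\lim_{T\to\infty}\frac1T\int_0^Tg(\varphi^t(z))\,dt,\qquad z\in\Gamma .
\end{equation}
By unique ergodicity, the limit is uniform and does not depend on $z$.
Each function $\dot r_e/r_e$ has zero mean, and by (B) these functions do not all coincide. Hence $\gamma>0$.

Let $\calS(m,C)$ be the set of solutions of (\ref{eq:full}) such that
$$
|z(0)-z^0(0)|\le Cm,\qquad |\dot x(0)|\le C .
$$

\begin{thm}
\label{thm:time}
Suppose that (A), (B) and (C) hold.
\begin{itemize}
\item[(i)] For any $C,\eps>0$ there are $c_1,c_2>0$ such that every solution in $\calS(m,C)$ satisfies
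$$
|q(t)-q^0(t)|\le c_1m\,e^{2(\gamma+\eps)t}
$$
for all $t\ge0$ for which the right side is less than $c_2$.
\item[(ii)] There is $C_0>0$ such that for any $R,\eps>0$ and all small $m>0$ the set $\calS(m,C_0)$
contains a collision free solution with $|x(0)|\le C_0$ for which
$$
\diam q(t)>R\quad\mbox{at some time}\quad 0<t\le\frac{1+\eps}{2\gamma}\ln\frac1m .
$$
\end{itemize}
\end{thm}

Fix $C\ge C_0$ and $R>\max_\Gamma\diam q$. Let $T_R(m)$ be the infimum of the times $t>0$
at which $\diam q(t)>R$ for some solution in $\calS(m,C)$. Theorem \ref{thm:time} gives
$$
\lim_{m\to0}\frac{T_R(m)}{\ln(1/m)}=\frac1{2\gamma}.
$$
The limit does not depend on $R$. So, on the scale $\ln(1/m)$, the restricted approximation
is lost and the system can be dispersed at one and the same moment.

\begin{rem}
The initial data in (ii) stay in a compact set without collisions as $m\to0$.
In particular, the initial energy, momentum and angular momentum of the light body are $O(m)$.
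We make no claim about the probability of such motions, or about their behavior after the diameter has reached $R$.
It is essential that the bodies are points.
\end{rem}

\section{Proofs}

The proofs use two results which are postponed: Theorem \ref{thm:local} on a single flight (section \ref{sec:reg}),
and Proposition \ref{prop:disperse} on the control system (section \ref{sec:attain}).
We also use Saari's theorem \cite{Saa} that initial data leading to a collision have measure zero.

\subsection{Averaging}

Fix a compact set $\calZ$ of collision free states of the heavy bodies, and $\rho_0>0$ such that $r_e\ge10\rho_0$ on $\calZ$.
Let $\chi(y)$ be a smooth function equal to $1$ for $|y|\le\rho_0$ and to $0$ for $|y|\ge2\rho_0$.
To remove the recoil during an encounter, set
$$
y_i=x-q_i,\qquad k_i=M_i+m,\qquad Q_i=q_i+\frac m{k_i}\chi(y_i)y_i .
$$
For $|y_i|\le\rho_0$, the point $Q_i$ is the center of mass of the bodies $q_i$ and $x$. We always have $Q-q=O(m)$.
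The slow variables are
$$
Z=(Q,\dot Q),\qquad K=\calE-H(Z).
$$

\begin{lem}
\label{lem:slow}
Let $m$ be small. As long as $Z\in\calZ$,
\begin{equation}
\label{eq:slow}
\ddot Q=\nabla U(Q)+f,\qquad \dot K=-\langle\dot Q,f\rangle,\qquad |f|\le C(m+K_+).
\end{equation}
Unless $\rho_0<|y_i|<2\rho_0$ for some $i$, we have $f=O(m)$, and this bound does not depend on the velocities.
If $|y_i|\le\rho_0$, then
\begin{equation}
\label{eq:Kin}
K=\frac{mM_i}{k_i}\Big(\frac{|\dot y_i|^2}2-\frac{k_i}{|y_i|}\Big)+O(m).
\end{equation}
If $|y_i|\ge\rho$ for all $i$, where $\rho\le\rho_0$, then $\dot Q-\dot q=O(m+m|\dot x|)$ and
\begin{equation}
\label{eq:Kout}
K=\frac m2|\dot x|^2(1+O(m))+O(m|\dot x|+m/\rho).
\end{equation}
\end{lem}

\begin{proof}
If $|y_i|\le\rho_0$, the mutual attraction of $q_i$ and $x$ cancels in $\ddot Q_i$, and the remaining forces differ from $\nabla U(Q)$ by $O(m)$.
Splitting the kinetic energy of the pair into the energy of its center of mass and the relative energy gives (\ref{eq:Kin}).
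If all $|y_i|\ge2\rho_0$, then $Q=q$ and clearly $f=O(m)$.

Differentiating the definition of $Q$ gives the estimate for $\dot Q-\dot q$, and (\ref{eq:Kout}) follows.
In the zone $\rho_0<|y_i|<2\rho_0$ a second differentiation gives $f=O(m+m|\dot x|^2)$.
By (\ref{eq:Kout}) this is $O(m+K_+)$. The formula for $\dot K$ is the conservation of $\calE$.
\end{proof}

In particular, $\ln(m+K_+)$ is a Lipschitz function of time.

Next we describe an arbitrary fast motion of the light body. Given $\rho<\rho_0$, divide the trajectory into
passages through the balls $|y_i|\le\rho$ and flights outside these balls.

\begin{lem}
\label{lem:aver}
Fix $T,R,\kappa_1,\eta>0$. For every sufficiently small $\rho$ there is $V_1$ with the following property.
Suppose that on $[0,\tau]$, $\tau\le T$, a solution satisfies $Z\in\calZ$ and $|x|\le R$, and that $mV_1^2\le2K(0)\le\kappa_1$.
Then each complete flight joins two different balls, say the $i$-th and the $j$-th.
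Set $\theta_{ij}=1$ during this flight and the next passage, and define $\theta$ arbitrarily on the remaining initial and final pieces.
Then for $0\le t\le\tau$
\begin{align}
\Big|\int_0^t\Big(f-2K\sum\theta_e\nabla\ln r_e\Big)dt\Big|&\le\eta K(0),\label{eq:av1}\\
\Big|K(t)-K(0)+2\int_0^tK\sum\theta_e\frac{\dot r_e}{r_e}\,dt\Big|&\le\eta K(0).\label{eq:av2}
\end{align}
Here $r_e=r_e(Q)$.
\end{lem}

\begin{proof}
Set $V=\sqrt{2K/m}$. By (\ref{eq:slow}), $K$ and $V$ stay within constant factors of their initial values,
$f=O(K)$, and $mV=O(1/V)$. Below, the constants in $O(\cdot)$ do not depend on $\rho$,
and $o(1)$ refers to $V_1\to\infty$ with $\rho$ fixed.

During a flight we have $|\dot x|=V(1+o(1))$ by (\ref{eq:Kout}), while $\dot q=O(1)$ and $\ddot x=O(\rho^{-2})$.
Since $|x|\le R$, a flight lasts $O(1/V)$, and $\dot x$ changes on it by $o(1)$.
During a passage through the $i$-th ball, (\ref{eq:Kin}) gives
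$$
\frac{d^2}{dt^2}\frac{|y_i|^2}2=|\dot y_i|^2-\frac{k_i}{|y_i|}+O(1)\ge\frac{V^2}2 .
$$
So a passage lasts $O(\rho/V)$. The lower bound $V^2/2$ also holds for every $i$ during a flight,
and therefore a flight cannot end on the ball on which it began.

A flight from the $i$-th ball to the $j$-th has velocity $v=V(n_{ij}+O(\rho))$.
Together with the next passage it takes time $\sigma=(r_{ij}+O(\rho))/V$. Hence
\begin{equation}
\label{eq:impulse}
mv=\frac{2K}{r_{ij}}\,(n_{ij}+O(\rho))\,\sigma .
\end{equation}

During a passage through the $i$-th ball, the derivative of $M_i\dot q_i+m\dot x$ is $M_i\nabla_iU+O(m)$.
At all other times the derivative of $M_i\dot q_i$ is $M_i\nabla_iU+O(m\rho^{-2})$.
Also $\dot Q-\dot q=O(mV)$ during flights. So between any two moments belonging to flights,
$$
\int M_if_i\,dt=\sum m(v_{\rm in}-v_{\rm out})+o(1)K(0),
$$
where the sum is over the passages through the $i$-th ball.
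Now collect the terms belonging to the same flight.
A flight from $i$ to $j$ contributes $mv$ to the body $j$ and $-mv$ to the body $i$, up to $o(m)$.
We have $M_j\nabla_j\ln r_{ij}=n_{ij}/r_{ij}=-M_i\nabla_i\ln r_{ij}$.
By (\ref{eq:impulse}), the integral $F(t)$ in (\ref{eq:av1}) is therefore $(O(\rho)+o(1))K(0)$.
The incomplete pieces contribute only $O(K/V)$.

By (\ref{eq:slow}), the expression in (\ref{eq:av2}) equals $-\int_0^t\langle\dot Q,dF\rangle$.
Since $\ddot Q$ is bounded, integration by parts shows that it is $O(\max|F|)$.
\end{proof}

Set $\kappa=K(0)$ and $\lambda=K/K(0)$. By Lemma \ref{lem:aver}, the pair $(Z,\lambda)$ satisfies the integrated form of the system
\begin{equation}
\label{eq:lambda}
\ddot q=\nabla U+2\kappa\lambda\sum\theta_e\nabla\ln r_e,\qquad
\dot\lambda=-2\lambda\sum\theta_e\frac{\dot r_e}{r_e},\qquad\lambda(0)=1,
\end{equation}
with an error $O(\eta)$. For $\kappa>0$ this is system (\ref{eq:control}). It also makes sense for $\kappa=0$,
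when it describes the acceleration of a body which is fast but still has negligible energy.

We will also need the following observation. Suppose that $|q_i|\le R-1$ for all $i$ and $2\rho_0<1$.
For $|x|\ge R$ and large $K/m$, the function $|x|^2$ is strictly convex in $t$. Hence
\begin{equation}
\label{eq:interval}
\{t:|x(t)|\le R\}\ \mbox{is an interval, and $f=O(m)$ outside it.}
\end{equation}

\subsection{Shadowing collision chains}

A configuration is in general position if no three bodies are collinear.
An edge $\{i,j\}$ is free if no other body lies on the segment $[q_i,q_j]$.

\begin{dfn}
A solution of (\ref{eq:lambda}) is simple if its time interval is divided into finitely many closed pieces such that
on each piece $\theta_e=1$ for a single edge $e$, this edge is free on the whole piece,
and the configuration is in general position at both ends of the piece.
\end{dfn}

\begin{lem}
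\label{lem:simple}
Consider a solution of (\ref{eq:lambda}) on $[0,T]$ with $\kappa\ge0$ and with $q(0)$ in general position.
It is a uniform limit of simple solutions with the same $\kappa$ and the same initial data,
defined on intervals $[0,T']$ with $T'\to T$.
\end{lem}

\begin{proof}
Write (\ref{eq:lambda}) as $\dot w=\sum\theta_eF_e(w)$, where $w=(z,\lambda)$.
If $e$ is not free at some point, the bodies lying on it divide it into free edges $e_l$.
At this point $r_e=\sum r_{e_l}$ and $dr_e=\sum dr_{e_l}$, and so
$$
F_e=\sum_l\frac{r_{e_l}}{r_e}F_{e_l}.
$$
Thus at every point the convex hull of the fields $F_e$ is generated by the free edges.

Fix $\eta>0$ and a compact neighborhood of the given solution. By compactness, there is $\delta>0$ with the following property.
For each $w$ in this neighborhood there is a set of edges, free on the whole $\delta$-ball around $w$,
such that every $F_e(w)$ is within $\eta$ of a convex combination of their fields at $w$.

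Take a time step $\sigma\ll\delta$. Suppose that after $l$ steps we have reached a point $w_l$ in general position.
Average the given control over $[l\sigma,(l+1)\sigma]$, and replace the resulting vector at $w_l$ by a convex combination as above.
Use the edges of this combination one after another, for the corresponding fractions of $\sigma$.
On each piece the solution is analytic. So if general position holds at the beginning of a piece, it fails only at finitely many moments.
Changing the durations by at most $\sigma^2$, we obtain general position at the end of every piece. Then
$$
w_{l+1}=w_l+\int_{l\sigma}^{(l+1)\sigma}\sum\theta_e(t)F_e(w_l)\,dt+O(\eta\sigma+\sigma^2).
$$
By the Gronwall inequality, the total error is $O(\eta+\sigma)$.
\end{proof}

Now we turn to true solutions. When $|y_i|\le\rho_0$ and the relative energy is positive, define $V>0$ by
$$
V^2=|\dot y_i|^2-2k_i/|y_i| .
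$$
By (\ref{eq:Kin}), $K=\frac12mV^2(1+O(m+V^{-2}))$.
Let $\omega^-\ne\omega^+$ be the unit vectors of the incoming and outgoing asymptotic velocities of the osculating hyperbola.
A state at the pericenter of the hyperbola, together with the time, is determined by
$$
S=(t,Z,\ln V),\qquad \omega^-,\qquad\omega^+ .
$$
The case $\omega^+=-\omega^-$ is a regularized collision. Note that at a pericenter $Z$ and $K$ do not depend on the choice of $\chi$.

\begin{dfn}
A $\delta$-beam at the body $i$ with axis $u$, $|u|=1$, is a family of pericenter states
in which $S$ and $\omega^-$ are $C^1$ functions of $\omega^+$ on the spherical cap $|\omega^+-u|\le\delta/4$, and
$$
|\omega^+-\omega^-|\ge\delta/2,\qquad \|DS\|\le V^{-1/2},\qquad\|D\omega^-\|\le1 .
$$
The values at $\omega^+=u$ are the central data of the beam.
The beam is aimed at the body $j$ if $|u-n_{ij}(Q)|\le\delta/8$ for the central $Q$.
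\end{dfn}

If $V$ is large, a $\delta$-beam aimed at $j$ contains a $\delta'$-beam aimed at $j$ for any given $\delta'\le\delta/4$.
We call this narrowing the beam.

\begin{thm}
\label{thm:local}
Fix $\calZ$, $\kappa_1$ and a small $\delta>0$. There is $V_1$ with the following property.
Consider a $\delta$-beam at $i$, aimed at $j$, whose central data satisfy $Z\in\calZ$, $V\ge V_1$ and $mV^2\le\kappa_1$.
Suppose that the other bodies are at distance at least $\delta$ from $[Q_i,Q_j]$.
Let $u'$ be a unit vector with $|u'-n_{ij}|\ge\delta$.

Then some of the orbits of the beam follow the segment $[Q_i,Q_j]$ with an error $o(1)$,
and form at the next pericenter a $\delta$-beam at $j$ with axis $u'$.
This takes time $(r_{ij}+o(1))/V$, and $S$ changes along each orbit by $O(1/V)$.
\end{thm}

Here and in the next statement, $o(1)$ tends to zero as $V\to\infty$.

\begin{prop}
\label{prop:shadow}
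Let $(z(t),\lambda(t))$, $0\le t\le T$, be a simple solution of (\ref{eq:lambda}) with $\kappa\ge0$, and let $\eta>0$.
There are $\eta',\delta_0>0$ such that for every $\delta\le\delta_0$ there is $V_1$ with the following property.
Suppose that a $\delta$-beam is aimed at some body, and that its central data satisfy
$$
|Z-z(0)|+|mV^2/2-\kappa|\le\eta',\qquad V\ge V_1 .
$$
Then some of its orbits form, after time $T+o(1)$, another $\delta$-beam aimed at some body.
Up to that time they satisfy
\begin{equation}
\label{eq:shadow}
|Z(t_0+t)-z(t)|+\Big|\frac{K(t_0+t)}{K(t_0)}-\lambda(t)\Big|\le\eta,
\end{equation}
where $t_0$ is the initial time of the orbit.\footnote{The simple solution is continued slightly beyond $T$ with its last control.}
\end{prop}

\begin{proof}
Decreasing $\eta$, choose $\delta_0$ so that the following holds for states within $2\eta$ of the simple solution.
The edge currently in use is at distance at least $\delta_0$ from the other bodies.
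Near the ends of the pieces this is true for all edges, and there also $|n_{ij}-n_{jl}|\ge\delta_0$ whenever $i\ne j\ne l$.

Apply Theorem \ref{thm:local} repeatedly, choosing the next body according to the central time of the current beam.
Within a piece, send the light body back and forth along the edge in use.
This is allowed because $|n_{ij}-n_{ji}|=2$.
At the beginning of each piece, pass to its edge by at most three flights.
The construction can be continued as long as (\ref{eq:shadow}) holds.

Apply Lemma \ref{lem:aver}, with $\rho<\delta/2$, to the part of an orbit already constructed.
Its control coincides with the control of the simple solution outside a set of times of measure $o(1)$.
By the Gronwall inequality, the left side of (\ref{eq:shadow}) is less than $\eta/2$
if $\eta'$ and the error in Lemma \ref{lem:aver} are small.
The choice of $\eta'$ depends only on the system (\ref{eq:lambda}), and not on $\delta$.
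One more flight changes the left side by $O(1/V)$. So the construction continues to the end.
\end{proof}

In the last step, Theorem \ref{thm:local} allows us to take instead any axis $u'$ at distance at least $\delta$
from the direction of the last flight.

\subsection{Proof of Theorem \ref{thm:limit}}

Clearly (b) implies (a). Assume (a). Choose $\rho_0$ using the limit curve $q(t)$. Then $Q\to q$ uniformly.

First we show that $\dot Q$ is bounded. At moments when all $|y_i|\ge\rho_0$, conservation of energy bounds $\dot q$ and $m|\dot x|^2$,
and hence $\dot Q$. At all other moments $\ddot Q$ is bounded by Lemma \ref{lem:slow}.
This proves the claim if a moment of the first kind exists.
If it does not, the claim follows because $Q$ and $\ddot Q$ are bounded on $[0,T]$.

Thus $Z$ stays in a compact set, $K$ is bounded, and (\ref{eq:slow}) applies.
Along a subsequence, $Z\to(q,\dot q)$ and $K\to K^*=E-H(q,\dot q)$ uniformly. Moreover $\dot q$ is Lipschitz and $|\dot K^*|\le CK^*_+$.
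So either $K^*$ is a nonpositive constant, or $K^*>0$ on $[0,T]$.

In the first case $f\to0$, and (\ref{eq:limit}) holds with $\Delta=[0,T]$.
In the second case $K/m\to\infty$. Pass to a subsequence along which the intervals (\ref{eq:interval}) converge to an interval $\Delta$,
and the controls of Lemma \ref{lem:aver} converge weakly in $L^2$. Then (\ref{eq:av1}) gives (\ref{eq:limit}).
If $x$ is uniformly bounded, we can choose $R$ so that $\Delta=[0,T]$. This proves (c).

Now assume (c). The function $K^*=E-H$ is again a nonpositive constant or is positive everywhere.
It is enough to approximate $q$ and $E$ with any given accuracy for all small $m$.
We may use regularized solutions, since a small change of the initial data removes the collisions.

Suppose that $K^*\le0$, so that $q$ solves (\ref{eq:N}).
Take $Z(0)=(q(0),\dot q(0))$, and put the light body on a circular orbit around $q_1$ with $K(0)=K^*-\sqrt m+O(m)$.
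While $|y_1|\le\rho_0$ we have $f=O(m)$, and so $K\le-\sqrt m/2$.
By (\ref{eq:Kin}) the light body cannot reach $|y_1|=\rho_0$. Hence $Q\to q$.

Suppose that $K^*>0$ and $\Delta$ has empty interior. Then we start the light body far from the others,
moving away from them with kinetic energy $K^*$.

Finally, suppose that $K^*>0$ and $\Delta=[t_1,t_2]$, $t_1<t_2$. On $\Delta$ the pair $(q,K^*)$ solves (\ref{eq:control}).
Continue this solution a little beyond $t_2$, and move its initial configuration slightly into general position.
Then approximate it by a simple solution using Lemma \ref{lem:simple}. Let $\kappa=K^*(t_1)$.

Take a beam at the body 1 with axis $n_{12}$ and with constant $S$ and $\omega^-$.
Here $t=t_1$, $Z$ is the initial state of the simple solution, and $mV^2/2=\kappa$.
Choose $\omega^-$ so that $|\omega^--n_{12}|\ge1$ and the ray from $Q_1$ in the direction $-\omega^-$ contains no other body.
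For small $m$, Proposition \ref{prop:shadow} gives orbits which shadow the simple solution.
Choose the axis of the last beam along a ray which also contains no other body.

Before the first encounter and after the last one, the light body is close to these two rays (see (\ref{eq:passage}) below).
It leaves the ball $|x|\le R$ in time $O(1/V)$, and by (\ref{eq:interval}) it does not return.
So on these two time intervals $\int|f|\,dt\to0$, and $Z$ is close to the corresponding solutions of (\ref{eq:N}).
This proves (b). If $\Delta=[0,T]$, the collision chain covers all of $[0,T]$, so $x$ is bounded.
\qed

\subsection{Proof of Theorem \ref{thm:time}}

Take for $\calZ$ a compact neighborhood of $\Gamma$, and set $D(t)=|Z(t)-z^0(t)|$.
Fix $\tau>0$, and suppose that $D+m+K_+$ is small at a time $t$.
By (\ref{eq:slow}) and the Gronwall inequality, this quantity increases on $[t,t+\tau]$ at most by a factor $C_\tau$, and
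\begin{equation}
\label{eq:D}
D(t+\tau)\le2\max_\Gamma\|D\varphi^\tau\|\,D(t)+C_\tau(m+K_+(t)).
\end{equation}

\medskip

\noindent{\it Proof of (i).}
Set $\Lambda=e^{2(\gamma+\eps)\tau}$. By (A) and (\ref{eq:gamma}), we can choose $\tau$ so large that
$4\max_\Gamma\|D\varphi^\tau\|\le\Lambda$, and that
$$
\int_\Delta g(z^0(t))\,dt\le(\gamma+\eps/2)\tau
$$
for every interval $\Delta$ of length at most $\tau$.
Let $D_l=D(l\tau)$ and $K_l=m+K_+(l\tau)$. By Lemma \ref{lem:slow}, $D_0+K_0=O(m)$.
We claim that, as long as $D_l+K_l$ is less than a small constant,
\begin{equation}
\label{eq:rec}
K_{l+1}\le\max(\Lambda K_l,\,C'm),\qquad D_{l+1}\le\frac\Lambda2D_l+C'K_l .
\end{equation}

The second inequality is (\ref{eq:D}). To prove the first one, fix a large constant $V_2$.
If $K_l\le mV_2^2$, then $K_{l+1}\le C'm$ by (\ref{eq:slow}).
Otherwise $K/m$ is large on $[l\tau,(l+1)\tau]$. Let $\Delta$ be the interval (\ref{eq:interval}).
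Outside $\Delta$, $K$ changes by $O(m)=O(K_l/V_2^2)$.
On $\Delta$, by Lemma \ref{lem:aver}, it is multiplied at most by
$$
\exp\Big(2\int_\Delta g(Z(t))\,dt\Big)+O(\eta).
$$
Since $Z$ is close to $z^0$, we get $K_{l+1}\le\Lambda K_l$ for small $\eta$ and large $V_2$.

By induction, (\ref{eq:rec}) gives $D_l+K_l=O(m\Lambda^l)$. Since $Q-q=O(m)$, this proves (i).
\qed

\medskip

The last stage of the proof of (ii) uses the following property of the control system.

\begin{prop}
\label{prop:disperse}
Let $N\ge3$, $K>0$, and let the state $z$ satisfy (C).
Then $\diam q$ is unbounded on the set of states attainable from $(z,K)$ by solutions of (\ref{eq:control}).
\end{prop}

\noindent{\it Proof of (ii).}
Let $0<\eps\le\gamma/4$. Let $B$ be a compact neighborhood of $z^0(0)$ in $\Gamma$ on which (C) holds.
Every point $z\in B$ visits the interior of $B$ at arbitrarily large times. Choose such a time $\tau>1$ for which
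$$
e^{\eps\tau}>2,\qquad\max_\Gamma\|D\varphi^\tau\|<e^{\eps\tau},\qquad\int_0^\tau g(\varphi^t(z))\,dt>(\gamma-\eps)\tau .
$$
Consider (\ref{eq:lambda}) with $\kappa=0$ and initial state $z$.
At each moment use an edge on which the maximum in the definition of $g$ is attained.
Then $\lambda(\tau)>e^{2(\gamma-\eps)\tau}$.
By Lemma \ref{lem:simple}, all these strict inequalities also hold for some simple solution ending in the interior of $B$.

Apply Proposition \ref{prop:shadow} to these simple solutions. By compactness of $B$, finitely many of them are enough.
Together with (\ref{eq:D}), this gives constants $\delta_\eps,\eta_\eps,C_\eps$, and for each $\delta\le\delta_\eps$ a constant $V(\eps,\delta)$,
for which the following step can be made.

\medskip

\noindent{\it Acceleration step.} Suppose that a $\delta$-beam is aimed at some body, and that its central data satisfy
$$
z^0(t)\in B,\qquad D+K\le\eta_\eps,\qquad V\ge V(\eps,\delta).
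$$
Then after a time $\tau\in[1,C_\eps]$ some of its orbits form a $\delta$-beam, aimed at some body, again with $z^0(t)\in B$.
The new values $K',D'$ on each of these orbits satisfy
\begin{equation}
\label{eq:step}
e^{2(\gamma-\eps)\tau}K\le K'\le C_\eps K,\qquad
\frac{D'}{K'}\le\frac12\,\frac DK+C_\eps .
\end{equation}

\medskip

The last inequality follows from (\ref{eq:D}), since $2e^{\eps\tau}e^{-2(\gamma-\eps)\tau}\le2e^{-5\eps\tau}<1/2$.
It shows that $D/K$ stays bounded when the step is repeated.
So we can repeat it until $K$ reaches a small constant independent of $m$.

We start with $\eps_0=\gamma/4$, $\delta=\delta_{\eps_0}$ and $V_0=V(\eps_0,\delta)$.
Take a $\delta$-beam at the body 1 with axis $n_{12}$, on which
$$
t=0,\qquad Z=z^0(0),\qquad V=V_0,
$$
and $\omega^-$ is a constant vector orthogonal to $n_{12}$.
As $m\to0$, the states of this beam stay in a compact set without collisions, and $z(0)=z^0(0)+O(m)$.
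This determines $C_0$, independently of $\eps$ and $R$.

Make the acceleration step with $\eps_0$ until $V$ is so large that, after narrowing the beam, the step with the given $\eps$ is allowed.
The number of these steps does not depend on $m$.
Then make the step with $\eps$ until the central value of $K$ first exceeds a small constant $\kappa_0$.
By (\ref{eq:step}), this happens no later than at the time
\begin{equation}
\label{eq:total}
\frac{\ln(1/m)}{2(\gamma-\eps)}+O(1).
\end{equation}
At that moment the central data lie in the compact set
$$
\{(z,K):\ \mathrm{dist}(z,B)\le C''\kappa_0,\quad\kappa_0\le K\le C''\kappa_0\},
$$
where $C''$ does not depend on $\kappa_0$ or $m$. If $\kappa_0$ is small, (C) holds on this set.

By Proposition \ref{prop:disperse} and Lemma \ref{lem:simple}, from each point of this set there is a simple solution which reaches $\diam q>R+1$.
By compactness, the neighborhoods given by Proposition \ref{prop:shadow} for finitely many of these solutions cover the set.
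Now $V$ is of order $m^{-1/2}$, so for small $m$ the proposition applies, after one more narrowing of the beam.
We obtain an orbit which reaches $\diam q>R$ after an additional time $O(1)$.

A small change of the initial data removes the collisions. Since $\eps$ in (\ref{eq:total}) is arbitrary, (ii) is proved.
\qed

\section{Attainable sets}

\label{sec:attain}

In this section we prove Proposition \ref{prop:disperse}. We use two facts about a finite family of analytic vector fields \cite{AS}.
\begin{itemize}
\item The orbit theorem of Nagano and Sussmann. The orbits of the family, with both directions of time allowed, are immersed submanifolds.
Their tangent spaces are the values of the Lie algebra generated by the family. We call these orbits leaves.
\item Krener's theorem. If the leaf of a point is open, then the set attainable from this point in positive time has nonempty interior.
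\end{itemize}
The use of recurrence to reverse time is a standard device of control theory, see \cite{Bon}.

By Galilean invariance, we may assume that the center of mass is at rest at the origin.
In normalized Jacobi coordinates, $q$ and $p=\dot q$ are $d\times(N-1)$ matrices, and the mass metric is Euclidean.
We have $\nabla(r_e^2/2)=qL_e$, where the $L_e$ form a basis of the space of symmetric matrices of order $N-1$.

Let $E=H(z)+K$. Let $\calM$ be the connected component of $z$ in the set of collision free states
with the given angular momentum $G$ and with $H<E$.
It is a manifold, since $G\ne0$ if $d=3$. On $\calM$ system (\ref{eq:control}) is generated by the analytic vector fields
$$
F_e=\big(p,\ \nabla U+2(E-H)\nabla\ln r_e\big).
$$
If $N=d=3$, we add to this family the generator of rotations about $G$, with both signs.
It commutes with the fields $F_e$, so it does not change the attainable values of $\diam q$.

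\begin{lem}
\label{lem:leaf}
The leaf of $z$ is open and dense in $\calM$.
\end{lem}

\begin{proof}
Suppose first that $N\ge d+1$, and call $q$ regular if it has rank $d$.
Let $F$ be one of the fields $F_e$. Set $I=\|q\|^2$ and $P=\langle q,p\rangle$. Then
\begin{equation}
\label{eq:LJ}
FI=2P,\qquad FP=2E+U(q).
\end{equation}
For a square matrix $B$ let
$$
\xi_B(q)=qB-I^{-1}\langle q,qB\rangle q .
$$
If $B$ is symmetric, the field $Y_B=(0,\xi_B)$ is a combination of the differences $F_e-F_{e'}$ with analytic coefficients.
Hence $Y_B$ and $X_B=[Y_B,F]$ are tangent to the leaves.
By (\ref{eq:LJ}), both fields annihilate $I$ and $P$. The $q$-component of $X_B$ is $\xi_B$.
Symmetric matrices generate the Lie algebra of all matrices.
So the Lie algebra generated by the fields $X_B$ contains a field with $q$-component $\xi_B$ for every $B$.

At a regular $q$, these vectors $\xi_B$ span the tangent space of the sphere $I=\mathrm{const}$.
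Also, the complete graph on a regular configuration is infinitesimally rigid.
This means that the vectors $qB$ with symmetric $B$ fill the orthogonal complement of the infinitesimal rotations.
So the fields $Y_B$ span all vectors $(0,\delta p)$ which are tangent to $\calM$ and annihilate $P$.
Thus near a regular point a leaf contains the whole level set of $(I,P)$ in $\calM$.

The function $U$ is analytic and not locally constant on the sphere.
So this level set contains a point where $dU(\xi_B)\ne0$ for some symmetric $B$.
For $W=[X_B,F]$, equations (\ref{eq:LJ}) give
$$
WI\equiv0,\qquad WP=dU(\xi_B),\qquad[W,F]I=2WP .
$$
These two fields supply the two missing directions. Hence every leaf containing a regular point is open.

Now let $N=d=3$. Let $\nu$ be the unit normal to the triangle, and $\zeta=\langle\nu,G\rangle$.
Call $q$ regular if it is not collinear and $\nu$ is not parallel to $G$.
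A triangle is infinitesimally rigid, and the vectors $\xi_B$ give all its deformations within its plane which preserve $I$.
With the added rotations, a leaf therefore contains the local level set of $(I,P,\zeta)$.
Let $I_1,I_2$ be the principal moments of inertia about the axes lying in the plane of the triangle,
and $G_1,G_2$ the corresponding components of $G$. Then
$$
F\zeta=\psi(q)=G_1G_2(I_2^{-1}-I_1^{-1}).
$$
For $X$ in the Lie algebra generated by the $X_B$, the field $W=[X,F]$ satisfies $WI\equiv0$, $WP=XU$ and $W\zeta=X\psi$.
At a generic point of the level set, a rotation of the triangle within its plane changes $\psi$ but not $U$,
while some change of shape changes $U$. This gives the directions of $\zeta$ and $P$.
The direction of $I$ is obtained as before. Again every leaf containing a regular point is open.

It remains to consider nonregular points.
The projection $(q,p)\mapsto q$ of $\calM$ is a submersion, except at collinear configurations when $d=3$.
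States with such configurations have codimension $2N-4\ge2$ in $\calM$.
The other nonregular configurations have codimension at least 2, unless $N=d+1$.
In that case they form the hypersurface $\det q=0$. The gradient of $\det q$ is orthogonal to the rotations,
so $F$ is transverse to this hypersurface outside a subset of $\calM$ of codimension 2.
At a point of transversality the leaf contains regular points.

Thus all leaves which are not open lie in a closed analytic subset of codimension at least 2.
Its complement is connected and is covered by disjoint open leaves, so it lies in a single leaf.
This is the leaf of $z$, because $z$ is regular by (C).
\end{proof}

\begin{lem}
\label{lem:unbounded}
The function $\diam q$ is unbounded on $\calM$.
\end{lem}

\begin{proof}
If $G=0$, then $\calM$ contains a state $(q,0)$. We can contract the configuration,
deform it until two bodies are very close compared with the diameter, and expand it again, keeping $U>-E$ all the time.

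Let $G\ne0$, and suppose that the diameter is bounded. First we show that $U$ is bounded on $\calM$.
The scaling $(q,p)\mapsto(q/\sigma,\sigma p)$ preserves $G$, and turns $H$ into the convex function $\sigma^2\|p\|^2/2-\sigma U$ of $\sigma$.
This function is less than $E$ at $\sigma=1$. If $U$ is large, it is also less than $E$ at $\sigma=(|E|+1)/U$, because $\|p\|^2<2(E+U)$.
So the scaled state lies in $\calM$, and hence $U\,\diam q\le C$. Then
$$
|G|^2\le I\|p\|^2\le C'(E+U)/U^2,
$$
which is impossible for large $U$.

Thus $\calM$ has compact closure without collisions, and $H$ attains its minimum at a point of $\calM$.
This is a relative equilibrium, so it lies in the plane orthogonal to $G$.
But for $N\ge3$ a relative equilibrium is never a local minimum, as shown by Moeckel \cite{Moe}.
Here is a short proof. For rigidly rotating planar states $H=|G|^2/(2I)-U$.
So the scale invariant function $\ln U+\frac12\ln I$ would have a local maximum on the space $\mathbb C^{N-1}$ of planar configurations.
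However, on any complex line not passing through the origin, $\ln U$ is subharmonic and $\ln I$ is strictly subharmonic.
\end{proof}

Let $\calA\subset\calM$ be the set attainable from $z$, and suppose that the diameter is bounded on $\calA$.
Let $\calW$ be the closure in $\calM$ of the interior of $\calA$.
By Lemma \ref{lem:leaf} and Krener's theorem, $\calW$ has nonempty interior. It is forward invariant under each $F_e$.

Consider the feedback
$$
F_0=\sum\theta_eF_e,\qquad\theta_e=r_e^{-2}/\Phi,\qquad\Phi=\sum r_e^{-2}.
$$
By (\ref{eq:control}), the field $F_0$ has the integral $c=K/\Phi$.
Its divergence in the phase space is $-2\sum\theta_e\dot r_e/r_e=\dot K/K$.
So it preserves the measure $dq\,dp/K$, and also the induced smooth measure on $\calM$. The identity
$$
\frac12\|p\|^2+c\,\Phi-U=E
$$
shows that the sets $\{c_1\le c\le c_2,\ \diam q\le R\}$ with $c_1>0$ are compact in $\calM$.

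The interior of $\calA$ is forward invariant under $F_0$. By the Poincar\'e recurrence theorem, almost all its points are recurrent.
The backward orbit of a recurrent point lies in the closure of its forward orbit.
Hence $\calW$ is invariant under $-F_0$ as well. Now
$$
-F_e=\theta_e^{-1}\Big(-F_0+\sum_{e'\ne e}\theta_{e'}F_{e'}\Big).
$$
By the product formula for flows, a closed set which is forward invariant under several fields is forward invariant under
their combinations with smooth positive coefficients. So $\calW$ is invariant under all the fields $\pm F_e$, and it is a union of leaves.
By Lemma \ref{lem:leaf}, $\calW=\calM$. This contradicts Lemma \ref{lem:unbounded}, and Proposition \ref{prop:disperse} is proved.
\qed

\section{Regularization}

\label{sec:reg}

In this section we prove Theorem \ref{thm:local}.
We use the elements of the osculating hyperbola as coordinates. They give estimates which are uniform in $V$, including at collisions.

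\subsection{Passage near a heavy body}

Write $y=y_i$ and $k=k_i$. For $|y|\le\rho_0$,
$$
\ddot y=-k\frac y{|y|^3}+b(Q,y),\qquad\ddot Q=\nabla U(Q)+mf_0(Q,y).
$$
The functions $b$ and $f_0$ are smooth, uniformly in $m$, and $b(Q,0)=0$. Set
$$
s=\frac{\langle y,\dot y\rangle}V,\quad a=\frac k{V^2},\quad
\alpha=\frac{\omega^+-\omega^-}2,\quad\beta=\frac{\omega^++\omega^-}2,\quad h=\sqrt{s^2+\frac{a^2}{|\alpha|^2}} .
$$
The eccentricity of the hyperbola is $1/|\alpha|$, and the pericenter is $s=0$. The standard parametrization of the hyperbola becomes
\begin{equation}
\label{eq:hyp}
y=\Big(h-\frac a{|\alpha|^2}\Big)\alpha+s\beta,\qquad|y|=h-a,\qquad
\dot y=\frac{Vh}{|y|}\,y_s,
\end{equation}
where $y_s=s\alpha/h+\beta$. The Laplace vector and the scaled angular momentum matrix are
\begin{align*}
A&=\Big(|\dot y|^2-\frac k{|y|}\Big)y-\langle y,\dot y\rangle\dot y=-\frac{k\alpha}{|\alpha|^2},\\
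L&=V(\dot yy^T-y\dot y^T)=\frac k{|\alpha|^2}(\alpha\beta^T-\beta\alpha^T).
\end{align*}
Conversely, $\omega^\pm=(LA\mp kA)/|A|^2$, and $|A|\ge k$. So $(A,L)$ and $(\omega^-,\omega^+)$ are smooth functions of each other.

Differentiating $s$ along a solution, we get
$$
\dot s=\frac{Vh}{|y|}\,\Theta,\qquad
\Theta=1+V^{-2}\Big(\frac{|y|}h\langle y,b\rangle-s\langle y_s,b\rangle\Big).
$$
With $s$ as the independent variable, the equations of motion are
\begin{align*}
\Theta\frac{dt}{ds}&=\frac{|y|}{Vh},\qquad
\frac{dZ}{ds}=(\dot Q,\nabla U+mf_0)\frac{dt}{ds},\qquad
\Theta\frac{d\ln V}{ds}=\frac{\langle y_s,b\rangle}{V^2},\\
\Theta\frac{dA}{ds}&=2\langle y_s,b\rangle y-\langle y,b\rangle y_s-\frac{s|y|}h\,b,\\
\Theta\frac{dL}{ds}&=\frac{\langle y_s,b\rangle}{V^2}L+\frac{|y|}h(by^T-yb^T).
\end{align*}
By (\ref{eq:hyp}), the right sides are smooth functions of $s,S,\omega^\pm$, even where $y=0$. This is the regularized system.

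Let $|s|\le\rho$, $a\le\rho$ and $|\alpha|\ge\delta/8$.
Then $y/\rho$, $b/\rho$, $y_s$ and $|y|/h$ are bounded together with their first derivatives in $S$ and $\omega^\pm$.
The bounds do not depend on $\rho$, $V$ or $m$. Hence $dS/ds=O(1/V)$ and $d\omega^\pm/ds=O(\rho^2)$ in the $C^1$ norm.
So the map along solutions between $s=0$ and $s=\pm\rho$ has the form
\begin{equation}
\label{eq:passage}
S\mapsto S+O(1/V),\qquad\omega^\pm\mapsto\omega^\pm+O(\rho^3),
\end{equation}
also in the $C^1$ norm. We fix $\rho$ small compared with $\delta$ and $\rho_0$. From now on the constants may depend on $\rho$.

For $s=\pm\rho$, formulas (\ref{eq:hyp}) give, in the $C^1$ norm,
\begin{equation}
\label{eq:exit}
y=\pm\rho\,\omega^\pm+O(V^{-2}),\qquad\dot y/V=\omega^\pm+O(V^{-2}).
\end{equation}

\subsection{Flight between two bodies}

Let $S_0$ be the central value of $S$ for the given beam, and let $V_0$ and $Q$ be the corresponding speed and configuration.
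Move the beam to the section $s=\rho$.
By (\ref{eq:passage}), it is there a graph over the outgoing direction $\omega$, on the cap $|\omega-u|\le\delta/5$.
On this graph $S=S_0+O(V_0^{-1/2})$ in the $C^1$ norm, and $D\omega^-$ is bounded.
Since the beam is aimed at $j$, the direction $n_{ij}$ lies inside the cap, at a fixed distance from its boundary.

For the flight we use the variables $(t,q,\dot q,x,\dot x/V_0)$ and the fast time $\tau=V_0t$.
At distances at least $\rho/2$ from the heavy bodies, the equations of motion are $O(1/V_0)$-close in the $C^1$ norm to the free motion of $x$,
with all the other variables frozen.
On the sections $s=\pm\rho$ we have $(q,\dot q)=Z+O(1/V_0)$ in the $C^1$ norm, because $mV_0\le\kappa_1/V_0$.

Denote the coordinates on the section $s=-\rho$ near the body $j$ by $\hat S,\hat\omega^-,\hat\omega^+$.
Regard $\hat\omega^+$ as a parameter in the cap $|\hat\omega^+-u'|\le\delta/3$.
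We require that the orbit leaving in the direction $\omega$ arrives, after fast time $\tau$, at the state $(\hat S,\hat\omega^-,\hat\omega^+)$.
This is a system of equations for $\omega,\tau,\hat S,\hat\omega^-$.
By (\ref{eq:exit}), it is $O(V_0^{-1/2})$-close in the $C^1$ norm to the system
$$
\hat S=S_0,\qquad\hat\omega^-=\omega,\qquad Q_i+(\rho+\tau)\omega=Q_j-\rho\,\hat\omega^-,
$$
and its derivative with respect to $\hat\omega^+$ is $O(V_0^{-2})$.

The limit system has the solution $\omega=n_{ij}$, $\tau=r_{ij}-2\rho$, which is uniformly nondegenerate.
The corresponding segment stays away from the other bodies.
Also $|\hat\omega^+-n_{ij}|\ge2\delta/3$, so the estimates of the previous subsection apply near the body $j$.
By the implicit function theorem, for large $V_0$ the exact system has a solution which is a $C^1$ function of $\hat\omega^+$, and
$$
\hat\omega^-=n_{ij}+o(1),\qquad\|D\hat S\|+\|D\hat\omega^-\|=O(V_0^{-2}).
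$$

Finally, move these states from $s=-\rho$ to $s=0$. By (\ref{eq:passage}), the new outgoing direction is
$\omega^+=\hat\omega^++O(\rho^3)$ in the $C^1$ norm.
So the image contains a graph over the cap $|\omega^+-u'|\le\delta/4$. On this graph
$$
\|DS\|=O(1/V)\le V^{-1/2},\qquad\|D\omega^-\|=O(\rho^3)+o(1)\le1,
$$
and $|\omega^+-\omega^-|\ge3\delta/4-O(\rho^3)-o(1)\ge\delta/2$. Thus it is a $\delta$-beam with axis $u'$.
The statements about the path, the time and the change of $S$ follow from (\ref{eq:hyp}), (\ref{eq:passage}) and the equations of the flight.
Theorem \ref{thm:local} is proved.
\qed

\end{document}
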